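# Two-dimensional sandpiles can be predicted in subpolynomial space and parallel time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moore and Nilsson proved in 1999 that predicting the abelian sandpile is P-complete in dimension at least 3 and lies in NC in dimension 1. They left dimension 2 open. We show that the two-dimensional sandpile can be stabilized exactly in deterministic space, and in parallel time, $2^{O(\sqrt{\log n\log\log n})}=n^{o(1)}$. It is therefore not P-complete unless all of P can be decided in space $n^{o(1)}$. When each site topples only polylogarithmically often, we place the problem in NC. Both results hold for every planar network of monotone nonexpansive gates with polynomially bounded values, including networks with feedback.

## 1. Introduction

Holroyd, Levine and Winkler [HLW] showed that every finite abelian processor can be built from a few simple gates. Their wires may cross freely. We study what abelian networks can compute in the plane, where the main example is the sandpile of Bak, Tang and Wiesenfeld.

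A site of $\mathbb Z^2$ holding at least four grains *topples* by sending one grain to each neighbor. The input is a configuration on a square, with heights written in unary and total length $n$. Either grains leaving the square are lost, or the square sits in an otherwise empty lattice. The *odometer* records how often each site topples before the configuration is stable. It determines the final configuration. The *prediction problem* asks whether a given site ever topples.

### Previous results

- Simulation solves the problem in polynomial time [T, MN]. I know of no earlier upper bound that gives evidence against P-completeness.
- Prediction is P-complete in dimension at least 3 and is in NC in dimension 1 [MN]. Dimension 2 is the main open question of the survey [FP], and it is still listed as open in October 2026 [Maj].
- The usual hardness proof fails in the plane because there is no crossing gadget [GG]. This obstruction does not itself give an algorithm.
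- *Acyclic* planar monotone Boolean circuits can be evaluated in NC [Y, DK]. Moore and Nilsson point out two reasons why this does not cover sandpiles: sandpiles have feedback, and a site may topple polynomially many times.
- Even for *freezing* sandpiles, where each site may topple only once, [GMP] obtains NC algorithms only for certain restricted sets of initial heights.

### New results

Logarithms are to base 2. Put $\Lambda(n)=2^{\sqrt{\log n\log\log n}}$. All algorithms are deterministic.

**Theorem 1.** *The odometer and final configuration of a two-dimensional sandpile can be computed*

1. *in space $\Lambda(n)^{O(1)}=n^{o(1)}$, and in parallel time $\Lambda(n)^{O(1)}$ with $2^{n^{o(1)}}$ processors;*
2. *for each fixed $\varepsilon>0$, in parallel time $O(n^\varepsilon)$ with quasipolynomially many processors.*

**Corollary 2.** *Suppose that two-dimensional prediction is P-hard under logspace or NC many-one reductions. Then $\mathrm P\subseteq\mathrm{DSPACE}(\Lambda(n)^{O(1)})$. The same follows if three-dimensional prediction reduces to two-dimensional prediction.*

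The corollary holds because such reductions use polylogarithmic space and have polynomial output length. By padding, its conclusion would let every time-$t$ computation be simulated in space $t^{o(1)}$. For comparison, Williams's simulation [W] uses space $O(\sqrt{t\log t})$. By the space hierarchy theorem, a P-hardness proof would also prove $\mathrm P\ne\mathrm{PSPACE}$.

**Theorem 3.** *If no site topples more than $H$ times, the odometer can be computed in parallel time $(1+H)(\log n)^{O(1)}$ with polynomially many processors. Moreover, the following problems are in NC:*

- *prediction of freezing sandpiles with arbitrary heights;*
- *the two-dimensional avalanche problem of [FP], in which one grain is added at a corner of a stable configuration;*
- *testing whether a configuration on a square is recurrent;*
- *computing the least fixed point of a planar monotone Boolean circuit with feedback.*

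Theorem 1 answers the P-completeness question negatively, assuming $\mathrm P\not\subseteq\mathrm{DSPACE}(n^{o(1)})$. It does not put the unrestricted problem in NC, and I leave that question open.

### Idea of the proof

We keep an approximation to the odometer and repeatedly halve its error. An error bound on the boundary of a set passes to its interior once that set is solved exactly. So it suffices to cut the set of sites with large error into small pieces, correct the approximation on the cuts, and solve the pieces recursively.

The set of sites with large error is unknown and may be very complicated. But planarity lets us cut it with a few paths from one fixed spanning tree, and each path is specified by its endpoints. The values on the cuts need not be guessed. Where the error is large, adding a constant corrects it. Where a cut crosses a small pocket of small error, a recursive computation from above supplies the correction. We try all choices of paths and check the results at the end.

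## 2. Planar systems

Let $G$ be a connected planar graph with vertex set $V$, and let $N=|V|$. Write $\Gamma(x)$ for $x$ together with its neighbors. Write $\partial Q$ for the set of vertices outside $Q$ that have a neighbor in $Q$. Intervals consist of integers. Operations and inequalities on vectors are coordinatewise.

A **planar system** is a map $F:[0,M]^V\to[0,M]^V$ such that, for every vertex $x$ and every integer $c\ge0$,

$$
u\le v+c\ \text{ on }\Gamma(x)\quad\Longrightarrow\quad F_x(u)\le F_x(v)+c. \tag{1}
$$

The case $c=0$ says that $F_x$ is monotone and depends only on $\Gamma(x)$. The other cases say that it is nonexpansive. The iterates $F^t(0)$ increase to the least fixed point $u^*$ and reach it by time $NM$. Every $v$ with $F(v)\le v$ satisfies $u^*\le v$.

An input of length $n\ge N+M$ consists of $G$, $M$ and a description of $F$. We assume that $F(u)$ is computable in NC from this description and $u$.

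**Theorem A.** *For every integer $k$ with $2\le k\le n$, the least fixed point of a planar system can be computed in parallel time*

$$k\,(\log n)^{O(\log n/\log k)}$$

*with $2^{O(k\log^4n)}$ processors. It can also be computed sequentially in space $k(\log n)^{O(\log n/\log k)}$.*

**Theorem B.** *The least fixed point $u^*$ of a planar system can be computed in parallel time $(1+\max u^*)(\log n)^{O(1)}$ with polynomially many processors.*

### Deduction of Theorems 1 and 3

Consider a planar directed multigraph. Vertex $x$ starts with $\sigma_x$ grains and has a positive threshold $\lambda_x$ that is at least its in-degree. A toppling removes $\lambda_x$ grains from $x$ and sends one along each outgoing edge. In the language of [HLW], each vertex is an adder followed by a toppler and a splitter. The map

$$
F_x(u)=\min\Big(M,\ \Big\lfloor\frac{\sigma_x+\sum_{y\to x}u(y)}{\lambda_x}\Big\rfloor\Big)
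$$

satisfies (1). Without the cap $M$, its iterates from 0 count topplings under the schedule in which, in each round, every vertex topples as often as its current pile allows. Hence $u^*$ is the odometer whenever the odometer is at most $M$.

For the sandpile on an $L\times L$ square, take $\lambda_x=4$, and let $s$ be the number of grains. Leave each lost grain at the site just outside the square where it lands. Each toppling increases the sum of the squared norms of the grain positions by 4. So $M=s(L+1)^2+1$ suffices.

On the infinite lattice, every edge that has been used can keep one grain at its endpoints forever, by always sending that grain back along the same edge [BLS]. Thus at most $s$ edges are used, and all topplings occur within distance $s$ of the square. This reduces the infinite case to a square of polynomial size.

Theorem 1 now follows from Theorem A. Take $k=\Theta(\Lambda(n))$ for part 1. Take $k=\Theta((\log n)^{C/\varepsilon})$, with $C$ a large constant, for part 2.

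Theorem 3 follows from Theorem B. Freezing sandpiles and Boolean circuits are systems with $M=1$. In the avalanche problem [FP] and in Dhar's burning test for recurrence [D], each site topples at most once.

## 3. Cutting with tree paths

Fix a spanning tree $T$ of $G$, which can be computed in NC. A **$T$-path** is the vertex set of a path in $T$, or the empty set. It is specified by $O(\log N)$ bits.

The other objects constructed in this section appear only in the correctness proofs. The algorithms never have to find them.

Recall that a *tree decomposition* assigns a set of vertices, called a bag, to each node of a tree. Every vertex and every edge must lie in a bag, and the nodes whose bags contain a given vertex must form a subtree. The next lemma is a form of a standard construction [LT, RS, E]. It is our only use of planarity.

**Lemma 4.** *Let $X\subseteq V$ be nonempty and connected. Then $G-X$ has a tree decomposition with at most $2N$ nodes in which every bag $B$ is a union of three $T$-paths and $X\cup B$ is connected.*

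*Proof.* Root $T$ at a vertex of $X$. For $v\notin X$, let $P(v)$ be the path from $v$ toward the root, stopped just before its first vertex in $X$.

Contract $X$ to a vertex $\rho$, remove loops and duplicate edges, and put $P(\rho)=\emptyset$. The resulting graph is planar. The edges from the vertices outside $X$ to their parents form a spanning tree $T'$ of it, rooted at $\rho$. If there are fewer than three vertices, the single bag $V\setminus X$ suffices. Otherwise add edges to obtain a plane triangulation.

The nodes of the decomposition are the faces. Two faces are adjacent if they share an edge outside $T'$. By planar duality this defines a tree. Give the face $xyz$ the bag $P(x)\cup P(y)\cup P(z)$.

Every vertex and edge of $G-X$ lies in a bag. A bag contains $v$ exactly when its face touches the subtree of $T'$ rooted at $v$. A closed curve running closely around that subtree visits exactly these faces. It crosses $T'$ only once, at the edge from $v$ to its parent. So these faces are connected in the decomposition. ∎

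Call $R\subseteq V$ a **region** if $G-R$ has exactly one or two connected components. A region need not be connected. For $k\ge2$, put $p=k(6+\lceil\log N\rceil)$.

**Lemma 5 (cutting lemma).** *Let $R$ be a region with $|R|\le m$, and let $A\subseteq R$ be arbitrary. There is a union $S$ of $p$ $T$-paths such that:*

*(a) every vertex of $S\setminus A$ lies in a region $Q\subseteq R$ with $|Q|\le m/k$ and $\partial Q\subseteq A$;*

*(b) every vertex of $A\setminus S$ lies in a region $P$ with $|P|\le m/k$ and $\partial P\subseteq S\cup(V\setminus A)$.*

*Proof.* Call the components of $G-A$ *pockets*. Since $R$ is a region, $V\setminus R$ is contained in two pockets $C_1,C_2$, which may coincide.

**Step 1: all but a few pockets lie in regions as in (a).** Contract each pocket to a node, keeping the vertices of $A$ as nodes. Choose a spanning tree of the contracted graph, rooted at $C_1$. The weight of a node is the number of vertices of $R$ that it contains.

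For each node with children, designate one child as *heavy*. If some child's subtree contains $C_2$, choose that child. Otherwise choose a child whose subtree has maximum weight. The *light part* of a node is its subtree with the subtree of its heavy child, if any, removed.

We use the usual heavy-path count [ST]. A node $z$ of positive weight lies in its own light part, and in one further light part for each non-heavy edge on the path from the root to $z$. At most one of these edges starts at a proper ancestor of $C_2$. Across each of the others, the subtree weight at least halves. So $z$ lies in at most $2+\log N$ light parts.

Call a pocket *bad* if it is $C_1$ or $C_2$, or if its light part has weight greater than $m/k$. There are at most $2+k(2+\log N)$ bad pockets.

Let $C$ be any other pocket. The vertices outside its light part form one or two connected sets, and these contain $C_1\cup C_2$. Hence the light part lies in $R$ and has at most $m/k$ vertices. Remove from $V$ the one or two components of $G-C$ that contain those connected sets, and call the remainder $Q$. Then $Q$ is a region that contains $C$ and lies in the light part. Also $\partial Q\subseteq\partial C\subseteq A$.

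Consequently, (a) holds for every set $S$ that avoids the bad pockets.

**Step 2: connect the bad pockets.** Root $T$ at a vertex of $C_1$. For each other bad pocket, take a vertex of least depth in it. Follow $T$ from the parent of that vertex toward the root, stopping just before the first vertex in a bad pocket. This path joins the pocket to a bad pocket of smaller least depth.

The union $X$ of the bad pockets and these paths is therefore connected. It contains $V\setminus R$, so $|V\setminus X|\le m$.

**Step 3: cut the rest.** Take the decomposition of $G-X$ from Lemma 4. Root it, and assign each vertex to the highest node whose bag contains it. Repeatedly select a lowest node whose remaining subtree has more than $m/k$ assigned vertices, and remove that subtree. At most $k$ nodes are selected.

Each component of the tree minus the selected nodes has at most $m/k$ assigned vertices. Hence deleting the selected bags from $G-X$ leaves components of size at most $m/k$.

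Let $S$ be the union of these bags and the paths from Step 2. It uses at most $2+k(2+\log N)+3k\le p$ paths. It avoids the bad pockets, so (a) holds.

Each vertex of $A\setminus S$ lies in a component $P$ of $G-(X\cup S)$, and $|P|\le m/k$. Since $G$ and $X\cup S$ are connected, so is $G-P$. Thus $P$ is a region. Finally, $\partial P\subseteq X\cup S\subseteq S\cup(V\setminus A)$. ∎

## 4. Making the fixed point unique

Call a system **strict** if it satisfies the following comparison principle:

> If $u(x)\le F_x(u)$ and $F_x(v)\le v(x)$ at every vertex $x$ where $u(x)>v(x)$, then $u\le v$.

A strict system has a unique fixed point. We make any system strict by a perturbation like the standard one that removes zero cycles from mean-payoff games. It uses the functions $\lfloor(U+i)/K\rfloor$ that appear in the meagerization identity of [HLW].

**Lemma 6.** *Let $F$ be a planar system with $M\ge1$, and let $K=NM+1$. For $U\in[0,KM]^V$ and $0\le i<K$, put $U^{[i]}=\lfloor(U+i)/K\rfloor$. Then*

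$$
\widehat F_x(U)=\max\Big(0,\ \max_{0\le i<K}\big(K\,F_x(U^{[i]})-i-1\big)\Big)
$$

*defines a strict planar system on $G$ with range $[0,KM]$. Its fixed point $U^*$ satisfies $u^*=\lceil U^*/K\rceil$.*

*Proof.* **Property (1).** Suppose $U\le W+c$ on $\Gamma(x)$. Given $i$, write $i+c=qK+j$ with $0\le j<K$. Then $U^{[i]}\le W^{[j]}+q$ on $\Gamma(x)$, so

$$K F_x(U^{[i]})-i-1\le K F_x(W^{[j]})-j-1+c.$$

Taking maxima proves (1) for $\widehat F$.

**Strictness.** Suppose $U,W$ satisfy the hypothesis of the comparison principle, but $\delta=\max(U-W)>0$. Let $Z$ be the set where this maximum is attained. For $x\in Z$,

$$0<U(x)\le\widehat F_x(U)\le\widehat F_x(W)+\delta\le W(x)+\delta=U(x).$$

Hence $U(x)=K F_x(U^{[i]})-i-1$ for some $i$.

Put $U'=U-\mathbf 1_Z$. Since $U'\le W+\delta-1$, we have $\widehat F_x(U')\le U(x)-1$. So $U'^{[i]}\ne U^{[i]}$, which means that some $y\in Z$ satisfies

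$$U(y)\equiv-i\equiv U(x)+1\pmod K.$$

The residues of $U$ on $Z$ are thus closed under adding 1. This forces $|Z|\ge K>N$, a contradiction.

**The fixed point.** Since $(Ku^*)^{[i]}=u^*$ for every $i$, we have $\widehat F(Ku^*)\le Ku^*$. Hence $U^*\le Ku^*$.

Conversely, we claim that $U^*\ge K\,F^t(0)-t$ for $0\le t\le NM$. This is clear for $t=0$. If it holds for $t$, then $(U^*)^{[t]}\ge F^t(0)$, and the term $i=t$ in the definition of $\widehat F$ gives it for $t+1$. At $t=NM$ we obtain $U^*>Ku^*-K$. ∎

The map $\widehat F$ is again computable in NC, and its range is polynomial in $n$.

## 5. Proof of Theorem A

In Sections 5.1 and 5.2, $F$ is a strict planar system with range $[0,M]$.

### 5.1 The algorithm

Let $a\le b$ be vectors in $[0,M]^V$, and let $a\le u\le b$.

- Call $u$ an **$(a,b)$-subsolution** if $u(x)\le F_x(u)$ wherever $u(x)>a(x)$. It is *carried by* $R$ if $u=a$ outside $R$.
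- Call $u$ an **$(a,b)$-supersolution** if $u(x)\ge F_x(u)$ wherever $u(x)<b(x)$. It is *carried by* $R$ if $u=b$ outside $R$.

The vector $a$ is an $(a,b)$-subsolution. By monotonicity, so is any maximum of $(a,b)$-subsolutions.

For each $t\ge0$ we construct two procedures with the following guarantees.

> $\mathrm{Up}_t(a,b)$ returns an $(a,b)$-subsolution that lies above every $(a,b)$-subsolution carried by a region of size at most $k^{t-1}$.
>
> $\mathrm{Down}_t(a,b)$ returns an $(a,b)$-supersolution that lies below every $(a,b)$-supersolution carried by a region of size at most $k^{t-1}$.

Neither procedure is told the region. Its output need not be carried by a small region.

The dual map $F^\circ(u)=M-F(M-u)$ is also a strict planar system. We define $\mathrm{Down}_t(a,b)$ to be $M-\mathrm{Up}_t(M-b,M-a)$, where $\mathrm{Up}_t$ is run for $F^\circ$. It is therefore enough to construct $\mathrm{Up}_t$ for all strict systems, given both procedures at level $t-1$.

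Set $\mathrm{Up}_0(a,b)=a$. This is correct because a set of size at most $1/k$ is empty. For $t\ge1$, let $J=\lceil\log(M+1)\rceil$.

**Procedure $\mathrm{Up}_t(a,b)$.** Run the following trial for every sequence $S_{J-1},\dots,S_0$ in which each $S_j$ is a union of $p$ $T$-paths.

Start with $\ell=a$. For $j=J-1,\dots,0$, put $e=2^j-1$ and perform these four operations:

1. $h\leftarrow\min(b,\ \ell+2e+1)$.
2. $d\leftarrow\mathrm{Down}_{t-1}(a,h)$.
3. $\ell'\leftarrow\max(\ell,\ d-e)$ on $S_j$, and $\ell'\leftarrow\ell$ elsewhere.
4. $\ell\leftarrow\mathrm{Up}_{t-1}(\ell',b)$.

Accept the final $\ell$ if it is an $(a,b)$-subsolution. Return the maximum of $a$ and all accepted vectors.

In every trial, $a\le h\le b$, and both $\ell$ and $\ell'$ stay between $a$ and $b$. So all calls are defined.

### 5.2 Correctness

The output is a subsolution, because of the acceptance test.

Fix a region $R$ with $|R|\le k^{t-1}$, and let $f$ be the greatest $(a,b)$-subsolution carried by $R$. We must exhibit an accepted trial that ends with $\ell\ge f$. Note first that

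$$
F_x(f)\le f(x)\qquad\text{whenever }x\in R\text{ and }f(x)<b(x). \tag{2}
$$

Otherwise, increasing $f(x)$ by 1 would give a larger subsolution carried by $R$.

We choose the sets $S_j$ successively, so that each round begins with

$$f\le\ell+2e+1, \tag{3}$$

$$\ell(x)\le F_x(\ell)\qquad\text{wherever }\ell(x)>f(x). \tag{4}$$

Both statements hold initially, since $\ell=a\le f$ and $2^J-1\ge M$.

Suppose they hold at the start of round $j$. Define

$$A=\{x:f(x)>\ell(x)+e\}.$$

Outside $R$ we have $f=a\le\ell$, so $A\subseteq R$. Let $S_j=S$ be the set given by Lemma 5 with $m=k^{t-1}$. By (3) and the definition of $A$,

$$
f\le h\ \text{ everywhere},\qquad h\le f+e\ \text{ on }A. \tag{5}
$$

**Claim 1: $f\le d$ everywhere.**

If $f(x)>d(x)$, then $f(x)>a(x)$, and $d(x)<h(x)$ by (5). Thus $f(x)\le F_x(f)$ and $F_x(d)\le d(x)$. Strictness gives $f\le d$.

**Claim 2: $d\le f+e$ on $S$.**

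On $A$ this follows from $d\le h$ and (5). For $x\in S\setminus A$, take a region $Q\ni x$ from Lemma 5(a). Define

$$\varphi=\min(h,f+e)\ \text{ on }Q,\qquad\varphi=h\ \text{ elsewhere}.$$

Then $a\le\varphi\le h$. Since $\partial Q\subseteq A$, we have $\varphi\le f+e$ on $Q\cup\partial Q$.

Suppose $\varphi(y)<h(y)$. Then $y\in Q\subseteq R$, $\varphi(y)=f(y)+e$, and $f(y)<b(y)$. By (1) and (2),

$$F_y(\varphi)\le F_y(f)+e\le f(y)+e=\varphi(y).$$

So $\varphi$ is an $(a,h)$-supersolution carried by $Q$, and $|Q|\le k^{t-2}$. The guarantee for $\mathrm{Down}_{t-1}$ gives $d(x)\le\varphi(x)\le f(x)+e$.

The two claims show that $f-e\le d-e\le f$ on $S$. Hence

$$
\ell'\ge f-e\ \text{ on }S\cup(V\setminus A),\qquad \ell\le\ell'\le\max(\ell,f)\ \text{ everywhere}. \tag{6}
$$

Write $\ell''=\mathrm{Up}_{t-1}(\ell',b)$ for the vector at the end of the round.

**Claim 3: $f\le\ell''+e$ everywhere.**

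Since $\ell''\ge\ell'$, by (6) we need only consider $x\in A\setminus S$. Take a region $P\ni x$ from Lemma 5(b), and define

$$\psi=\max(\ell',f-e)\ \text{ on }P,\qquad\psi=\ell'\ \text{ elsewhere}.$$

Then $\ell'\le\psi\le b$. By (6), $f\le\psi+e$ on $P\cup\partial P$.

Suppose $\psi(y)>\ell'(y)$. Then $y\in P$, $\psi(y)=f(y)-e$, and $f(y)>a(y)$. Since $f$ is a subsolution, (1) gives

$$\psi(y)=f(y)-e\le F_y(f)-e\le F_y(\psi).$$

So $\psi$ is an $(\ell',b)$-subsolution carried by $P$, and $|P|\le k^{t-2}$. The guarantee for $\mathrm{Up}_{t-1}$ gives $\ell''(x)\ge\psi(x)\ge f(x)-e$.

**Claim 4: $\ell''$ satisfies (4).**

Suppose $\ell''(x)>f(x)$. If $\ell''(x)>\ell'(x)$, the required inequality holds because $\ell''$ is an $(\ell',b)$-subsolution. Otherwise $\ell''(x)=\ell'(x)=\ell(x)$ by (6). Then (4) and monotonicity give $\ell''(x)\le F_x(\ell)\le F_x(\ell'')$.

For $j\ge1$ we have $e=2(2^{j-1}-1)+1$. So Claims 3 and 4 are exactly (3) and (4) for the next round.

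In the last round $e=0$. The final vector $\ell$ therefore satisfies $\ell\ge f$ and (4). To see that it is accepted, let $\ell(x)>a(x)$. If $\ell(x)>f(x)$, apply (4). Otherwise $f(x)=\ell(x)>a(x)$, and

$$\ell(x)=f(x)\le F_x(f)\le F_x(\ell).$$

Thus $\ell$ is an $(a,b)$-subsolution. This proves the guarantee for $\mathrm{Up}_t$.

### 5.3 Computing the fixed point, and the cost

Given any planar system, attach a new leaf $r$ to $G$ and set $F_r\equiv0$. Apply Lemma 6 to the enlarged system. Its fixed point $U^*$ vanishes at $r$, so it is a $(0,KM)$-subsolution carried by the region $V\setminus\{r\}$.

Let $t^*=1+\lceil\log N/\log k\rceil$, and run $\mathrm{Up}_{t^*}(0,KM)$ for $\widehat F$. The output is at least $U^*$ by the guarantee. It is at most $U^*$ by strictness. We then recover $u^*=\lceil U^*/K\rceil$.

Here $J=O(\log n)$, and a trial is specified by

$$\beta=O(Jp\log N)=O(k\log^3n)$$

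bits. Each trial makes $2J$ recursive calls in sequence. Its other operations are coordinatewise arithmetic, membership tests for tree paths, and an evaluation of $\widehat F$ or its dual. All are in NC. The maximum over trials is taken by a binary tree of depth $\beta$.

Running the trials in parallel, the time $D_t$ and total work $Z_t$ satisfy

$$
D_t\le2J\,D_{t-1}+k(\log n)^{O(1)},\qquad Z_t\le2^\beta\big(2J\,Z_{t-1}+n^{O(1)}\big).
$$

Since $t^*=O(\log n/\log k)$, these give the stated parallel bounds.

For the space bound, compute one output coordinate at a time. Enumerate the trials with a $\beta$-bit counter and keep a running maximum. Do not store intermediate vectors, but recompute each entry when it is requested. Under this standard method of composition, the space requirements of the successive calls add. The space therefore satisfies the same recurrence as $D_t$. This proves Theorem A. ∎

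## 6. Proof of Theorem B

First let $M=1$, and identify vectors with subsets of $V$. Call $Z$ *closed* if $F(Z)\subseteq Z$. Write $\mathrm{cl}(C)$ for the least closed set containing $C$.

**Lemma 7.** *If $F(\emptyset)=\emptyset$ and $C$ is nonempty and connected, then $\mathrm{cl}(C)$ is connected and can be computed in NC.*

*Proof.* The closure is obtained by iterating $Z\mapsto Z\cup F(Z)$. Since $F(\emptyset)=\emptyset$ and $F$ is local, each added vertex has a neighbor in $Z$. So the closure is connected.

Say that $W$ *supports* $x$ if $x\notin F(V\setminus W)$. This property is monotone in $W$ and depends only on $W\cap\Gamma(x)$. The set $U=V\setminus\mathrm{cl}(C)$ is the largest set that avoids $C$ and supports all of its own vertices.

Call $W$ *sound for* $S$ if $S\subseteq W$ and $W$ supports every vertex of $W\setminus S$. A union of sets sound for $S$ is sound for $S$.

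Let $\mathcal B$ be the family of unions of three $T$-paths that avoid $C$. It has $O(N^6)$ members. We use a balanced recursion in the style of [R]. For $B_1,B_2\in\mathcal B$, put $W_0(B_1,B_2)=B_1\cup B_2$. Let $W_{t+1}(B_1,B_2)$ be the union of $B_1\cup B_2$ with all those sets

$$
\bigcup_{1\le i,j\le4}W_t(B_i,B_j),\qquad B_3,B_4\in\mathcal B, \tag{7}
$$

that are sound for $B_1\cup B_2$.

Each level of this table is computable in NC from the previous level. Every $W_t(B_1,B_2)$ avoids $C$ and is sound for $B_1\cup B_2$. In particular, $W_t(\emptyset,\emptyset)\subseteq U$.

For the reverse inclusion, apply Lemma 4 with $X=\mathrm{cl}(C)$. It gives a tree decomposition of $G[U]$ with bags in $\mathcal B$. Let $\mathcal D$ be a nonempty subtree with at most two adjacent outside nodes, and let $B_1,B_2$ be their bags. If there is one such node, use its bag twice. If there is none, use $\emptyset$ twice.

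*Claim: if $\mathcal D$ has fewer than $2^t$ nodes, then $W_t(B_1,B_2)$ contains all its bags.*

This is vacuous for $t=0$. Suppose $\mathcal D$ has fewer than $2^{t+1}$ nodes. Choose a centroid $c$ of $\mathcal D$. If there are two outside nodes, let $c'$ be the median of these two and $c$. Otherwise let $c'=c$. Let $B_3,B_4$ be the bags of $c,c'$.

Each component of $\mathcal D-\{c,c'\}$ has fewer than $2^t$ nodes. It has one or two adjacent nodes, each of which is $c$, $c'$ or an outside node. By induction, the set $W$ in (7) contains all bags of $\mathcal D$.

It remains to check that $W$ is sound for $B_1\cup B_2$. Its vertices outside $B_1\cup\dots\cup B_4$ are supported, because the sets $W_t(B_i,B_j)$ are sound. A vertex $x\in(B_3\cup B_4)\setminus(B_1\cup B_2)$ occurs only in bags of $\mathcal D$. Hence $\Gamma(x)\cap U\subseteq W$. Since $U$ supports $x$, so does $W$. This proves the claim.

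Applying the claim to the whole decomposition gives $W_t(\emptyset,\emptyset)=U$ once $2^t>2N$. ∎

**Lemma 8.** *The least fixed point of any planar system with $M=1$ can be computed in NC.*

*Proof.* Let $Z_0=F(\emptyset)$, and replace $F_x$ by the constant 0 for each $x\in Z_0$. Now $F(\emptyset)=\emptyset$, and the desired set is $\mathrm{cl}(Z_0)$.

We merge clusters as in Borůvka's spanning tree algorithm. Maintain a closed set $Y$ and nonempty connected sets $C_1,\dots,C_q$ such that

$$\mathrm{cl}(Y\cup C_1\cup\dots\cup C_q)=\mathrm{cl}(Z_0).$$

Initially $Y=\emptyset$, and the $C_i$ are the singletons of $Z_0$.

In one round, apply Lemma 7 to all the $C_i$ in parallel, using the system $W\mapsto F(W\cup Y)\setminus Y$. This system maps $\emptyset$ to $\emptyset$ because $Y$ is closed. We obtain connected sets $D_i$ with $Y\cup D_i=\mathrm{cl}(Y\cup C_i)$. Put

$$Z=Y\cup\bigcup_iD_i,\qquad I=F(Z)\setminus Z.$$

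Every $x\in I$ is adjacent to $D_i$ for at least two indices $i$. Otherwise $Z$ would agree on $\Gamma(x)$ with one of the closed sets $Y\cup D_i$.

Compute the components of the graph induced on $I\cup\bigcup_iD_i$. Each contains some $D_i$. A component that contains $D_i$ for just one index equals that $D_i$. Add all such components to $Y$, obtaining $Y'$. The other components, of which there are at most $q/2$, form the new list. The closure of the total union is unchanged.

We check that $Y'$ is closed. Suppose $x\in F(Y')\setminus Y'$. Since $Y$ is closed, $x$ has a neighbor in a component $D_i$ that was added to $Y$. Also $x\in F(Z)\setminus Y\subseteq I\cup\bigcup_jD_j$. So $x$ lies in that same component, and hence in $Y'$, a contradiction.

After $O(\log N)$ rounds the list is empty, and $Y=\mathrm{cl}(Z_0)$. ∎

Now let $M$ be arbitrary. For $0\le j\le M$, let $u_j$ be the least fixed point of $\min(F,j)$. Thus $u_0=0$. For $j\ge1$, property (1) gives

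$$\min\big(F(u_{j-1}+1),\,j\big)\le u_{j-1}+1.$$

Hence $u_{j-1}\le u_j\le u_{j-1}+1$. The difference $u_j-u_{j-1}$ is the least fixed point of the Boolean planar system

$$w\longmapsto\min\big(F(u_{j-1}+w),\,j\big)-u_{j-1},$$

so Lemma 8 computes it in NC.

Always $u_j\le u^*$. Equality holds when $j=\max u^*$, because the cap then never affects the iterates from 0. We compute $u_1,u_2,\dots$ in turn and stop when $F(u_j)=u_j$. This proves Theorem B. ∎

## 7. Planarity alone is not enough

In the networks of Section 2, each vertex divides by at least the number of streams it adds. If the gates of [HLW] are allowed to amplify, planar networks become hard, even though no wires cross.

**Proposition 9.** *Given an acyclic series-parallel network of adders, splitters and primed or unprimed 2-topplers, fed with one letter, it is P-complete to decide whether the number of output letters is odd.*

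*Proof.* Evaluating the gates in binary shows membership in P.

The functions computed by such networks include $x$, $\lfloor x/2\rfloor$ and $\lceil x/2\rceil$. They are closed under sums and composition. Put $x_i=\lfloor x/2^i\rfloor$, and let $b_i(x)=x_i\bmod2$. Then

$$x+b_i(x)=2\lceil x_i/2\rceil+\sum_{j<i}\lceil x_j/2\rceil.$$

So a network of size polynomial in $i$ and $j$ computes $y=4x+b_i(x)+b_j(x)$. In binary, $\lfloor y/2\rfloor$ is $x$ followed by the AND of these two bits, and $\lceil y/2\rceil$ is $x$ followed by their OR.

Double the input to obtain the binary string 10, which supplies both constants. Then append the gate values of a given monotone circuit in topological order. This is a logspace reduction from the monotone circuit value problem, which is P-complete [G]. ∎

The counts in Proposition 9 are exponentially large. It remains open whether Theorem A holds for all planar monotone networks with polynomially bounded values, without the nonexpansiveness in (1).
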